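\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Si{\Sigma}
\def\De{\Delta}
\def\La{\Lambda}
\def\de{\delta}
\def\ep{\epsilon}
\def\na{\nabla}
\def\bn{\overline\nabla}
\def\lan{\langle}
\def\ran{\rangle}
\def\cL{\mathcal L}
\def\n{\mathbf n}
\def\dv{\operatorname{div}}
\def\Ric{\operatorname{Ric}}

\begin{document}

\title[Classification of minimal graphs of linear growth]
{Classification of minimal graphs of linear growth over manifolds of nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the entire minimal graphs of at most linear growth on one side over an arbitrary complete $n$-manifold of nonnegative Ricci curvature. Every harmonic function of linear growth is asymptotic to an entire solution of the minimal hypersurface equation, this solution is unique up to a constant, and all solutions of linear growth arise in this way. Hence these graphs obey a superposition principle, and they form a space of dimension at most $n+1$, with equality only over $\R^n$. We also obtain a half-space theorem for them.

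The main tool is an estimate of Cheng-Yau type for the difference of two solutions. It needs no bound on the sectional curvature and no lower bound on the volume.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout the paper, $\Si$ is a connected, complete, noncompact Riemannian manifold of dimension $n\ge2$ with nonnegative Ricci curvature, and $D$ is its Levi-Civita connection. The graph of a function $u$ is minimal in the product $\Si\times\R$ exactly when
\begin{equation}\label{MSE}
\dv\left(\frac{Du}{\sqrt{1+|Du|^2}}\right)=0.
\end{equation}
Fix $p\in\Si$, and let $d_p$ be the distance from $p$. We write $\mathscr M_1(\Si)$ for the set of smooth solutions of \eqref{MSE} on $\Si$ such that
$$u\ge-K(1+d_p)\qquad\text{for some constant }K.$$
We write $\mathscr H_1(\Si)$ for the vector space of harmonic functions $h$ on $\Si$ such that $|h|\le K(1+d_p)$ for some $K$.

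By Moser \cite{Mo} and Bombieri-De Giorgi-Miranda \cite{BDM}, $\mathscr M_1(\R^n)$ consists of the affine functions. Some growth condition is necessary when $n\ge8$ \cite{BDG}. Our main result determines $\mathscr M_1(\Si)$ for every $\Si$.

\begin{theorem}\label{main}
For each $h\in\mathscr H_1(\Si)$ there is exactly one entire solution $u=\Phi(h)$ of \eqref{MSE} with
$$u(p)=h(p),\qquad\lim_{x\to\infty}\frac{u(x)-h(x)}{d_p(x)}=0.$$
The map $\Phi$ is a bijection from $\mathscr H_1(\Si)$ onto $\mathscr M_1(\Si)$, and $\sup_\Si|D\Phi(h)|=\sup_\Si|Dh|$. Moreover, if $|Dh_1|,|Dh_2|\le L$ and $u_i=\Phi(h_i)$, then
\begin{equation}\label{bilip}
C^{-1}\sup_\Si|D(h_1-h_2)|\le\sup_\Si|D(u_1-u_2)|\le C\sup_\Si|D(h_1-h_2)|,
\end{equation}
where $C$ depends only on $n$ and $L$.
\end{theorem}

We recall the earlier work, starting with harmonic functions. By the gradient estimate of Cheng-Yau \cite{CY}, the elements of $\mathscr H_1(\Si)$ are Lipschitz, and a harmonic function whose negative part grows sublinearly is constant. Li-Tam \cite{LT} proved $\dim\mathscr H_1(\Si)\le n+1$. Cheeger-Colding-Minicozzi \cite{CCM} showed that equality forces $\Si=\R^n$, and that a non-constant element of $\mathscr H_1(\Si)$ splits a line off every tangent cone at infinity. The manifold itself need not split, by an example of Kasue-Washio \cite{KW}.

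For \eqref{MSE}, Rosenberg-Schulze-Spruck \cite{RSS} proved that positive entire solutions are constant if the sectional curvature is bounded below. Ding \cite{D1} and Colombo-Magliaro-Mari-Rigoli \cite{CMMR} removed that assumption. After work of Colombo-Mari-Rigoli \cite{CMR}, Ding \cite{D4} weakened positivity to sublinear growth of the negative part. In \cite{D3}, Ding introduced a capacity for minimal graphs and used it to prove a half-space theorem. He also showed that, under a lower Ricci bound, it detects the same parabolic manifolds as the classical capacity, and that for $\Ric\ge0$ the associated exterior solutions decay like the Green function. That comparison between \eqref{MSE} and the Laplace equation is our starting point.

Solutions of linear growth were studied by Ding-Jost-Xin \cite{DJX} and Ding \cite{D2} under Euclidean volume growth, by Colombo-Gama-Mari-Rigoli \cite{CGMR} under a bound on an intermediate Ricci curvature, and in \cite{D4} for small $K$. These papers prove gradient bounds and splitting at infinity. In \cite{CGMR} there is also a non-constant solution of linear growth on a manifold with $\Ric>0$, so the elements of $\mathscr M_1(\Si)$ need not be affine. As far as we know, there was no general existence theorem, uniqueness theorem or dimension bound, even for solutions with bounded gradient. Theorem \ref{main} gives all three.

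\begin{corollary}\label{dim}
Give $\mathscr M_1(\Si)$ the distance $|u(p)-v(p)|+\sup_\Si|D(u-v)|$.
\begin{enumerate}
\item $\mathscr M_1(\Si)$ is homeomorphic to $\R^k$, where $k=\dim\mathscr H_1(\Si)\le n+1$. We have $k=n+1$ if and only if $\Si$ is isometric to $\R^n$.
\item For $u,v\in\mathscr M_1(\Si)$ and $\alpha,\beta\in\R$, there is an entire solution $w$ of \eqref{MSE} with $w=\alpha u+\beta v+o(d_p)$. It is unique up to a constant.
\item All graphs of functions in $\mathscr M_1(\Si)$ are totally geodesic if and only if all functions in $\mathscr H_1(\Si)$ have parallel gradient.
\end{enumerate}
\end{corollary}

The next statement is a half-space theorem for entire graphs. Its case $u=0$ is the Liouville theorem of \cite{D4}.

\begin{corollary}\label{half}
Let $u\in\mathscr M_1(\Si)$, and let $v$ be any entire solution of \eqref{MSE} with $\max\{u-v,0\}=o(d_p)$. Then $v-u$ is constant.
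\end{corollary}

The growth order in Theorem \ref{main} cannot be raised. Given $\ep>0$, smooth the tip of a two-dimensional cone of angle slightly less than $2\pi$, keeping the curvature nonnegative. This surface has non-constant harmonic functions of growth $O(d_p^{1+\ep})$. It is parabolic and does not split, so every entire minimal graph over it is a slice (see \cite{CGMR}).

Both existence and uniqueness in Theorem \ref{main} come from the following local estimate.

\begin{theorem}\label{diff}
Let $u,v$ solve \eqref{MSE} on a ball $B_R(p)\subset\Si$, with $|Du|,|Dv|\le L$. There is a constant $C$ depending only on $n$ and $L$ such that
$$\sup_{B_{R/2}(p)}|D(u-v)|\le\frac CR\fint_{B_R(p)}|u-v|.$$
\end{theorem}

In $\R^n$ this follows from Schauder theory, because $Du$ and $Dv$ are H\"older continuous. Under a Ricci bound alone, even gradients of harmonic functions have no uniform modulus of continuity \cite{DN}. Moreover, the Bochner formula on the graph involves sectional curvatures.

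We use instead the monotone function $r\mapsto\sup_{B_r}|Du|^2$, whose increments control $u$ at each scale and are summable (\S2). In \S3 we treat a solution $\psi$ of the linearized equation on a range of scales where the total increment is small. Comparing $u$ with two nearby nonlinear solutions, we find a scale at which $\lan Du,D\psi\ran$ is nearly constant. The harmonic replacement of $\psi$ at that scale solves the linearized equation up to errors whose \emph{sum over all smaller scales} is small. This allows us to absorb the best Lipschitz constant. In \S4 we deduce Theorem \ref{diff} and the correspondence for Lipschitz solutions of a class of quasilinear equations. In \S5 we show that the elements of $\mathscr M_1(\Si)$ are Lipschitz, and complete the proofs.

Several ingredients have earlier sources. The use of mean value properties of $|Du|^2$ goes back to Li \cite{Li} and \cite{CCM}, and for minimal graphs to \cite{DJX,CGMR}. Summing comparison solutions over scales is familiar from homogenization \cite{AL} and nonlinear potential theory \cite{DM}. The gradient bound in \S5 follows the scheme of \cite{BDM}. The Sobolev inequality needed there is obtained from Reilly's formula, using the observation of Choi-Wang \cite{CW} that its second fundamental form term has opposite signs on the two sides of a hypersurface. An $L^2$ Michael-Simon inequality under $\Ric\ge0$ was recently proved by Deng \cite{De}. We give a direct proof of the local version for graphs that we need.

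\medskip
\noindent\textbf{Notational convention.} Balls $B_r$ are centered at $p$ unless another center is shown. We write $V(x,r)=\mathcal H^n(B_r(x))$, use $\fint$ for averages, and omit volume elements. We set
$$S(\psi,r)=\Big(\fint_{B_r}|D\psi|^2\Big)^{1/2},\qquad O(\psi,r)=\frac1r\inf_{c\in\R}\fint_{B_r}|\psi-c|,\qquad m_\psi(r)=\sup_{B_r}|D\psi|^2.$$
The Bishop-Gromov inequality $V(x,R)\le(R/r)^nV(x,r)$ for $r\le R$ is used without comment. The constant $C$ may change from line to line.

\section{Quasilinear equations and gradients of their solutions}

We first list the linear estimates that we need. By Buser's Poincar\'e inequality \cite{Bu},
\begin{equation}\label{Poin}
O(\psi,r)\le C\fint_{B_r}|D\psi|\le CS(\psi,r).
\end{equation}
Let $\cL=\dv(\mathcal AD\,\cdot)$, where $\mathcal A$ is measurable and symmetric with eigenvalues in $[\La^{-1},\La]$. The following statements hold with constants depending only on $n$ and $\La$.

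\begin{enumerate}
\item[(E1)] If $\cL\eta\ge0$ on $B_r$, then $\sup_{B_{r/2}}\eta\le C\fint_{B_r}|\eta|$.
\item[(E2)] There is $q=q(n)\in(1,2)$ such that $f\ge0$ and $\cL f\le0$ on $B_{4r}$ imply $\big(\fint_{B_{2r}}f^q\big)^{1/q}\le C\inf_{B_r}f$.
\item[(E3)] There is $\gamma\in(0,1]$ such that $\cL\psi=0$ on $B_r$ implies
$$S(\psi,r/4)\le C\,O(\psi,r),\qquad\Big(\fint_{B_{r/4}}|D\psi|^{2+2\gamma}\Big)^{\frac1{2+2\gamma}}\le CS(\psi,r).$$
\item[(E4)] If $\eta\in W^{1,2}_0(B_r)$ and $\cL\eta=g\in L^2(B_r)$, then $\fint_{B_r}|D\eta|\le Cr\fint_{B_r}|g|$.
\item[(E5)] There is $s=s(n)\in(1,2)$ such that $f\ge0$ and $\cL f\le-\mu\le0$ on $B_{4r}$ imply
$$\fint_{B_r}f+r\Big(\fint_{B_r}|Df|^s\Big)^{1/s}+r^2\fint_{B_r}\mu\le C\inf_{B_r}f.$$
\end{enumerate}

Here (E1) and (E2) are the mean value and weak Harnack inequalities given by Moser iteration \cite{SC}. The first part of (E3) follows from (E1) and Caccioppoli's inequality. The second is Meyers' estimate, which follows from Caccioppoli's inequality, the Sobolev-Poincar\'e inequality and Gehring's lemma for doubling measures (see \cite[Chapters 3 and 4]{BB}). The standard proofs of (E4) and (E5) are recalled in the Appendix.

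We also use Bakry's theorem \cite{Ba}: since $\Ric\ge0$, the Riesz transform $\mathcal R=D(-\De)^{-1/2}$ is bounded on $L^t(\Si)$ for every $1<t<\infty$, with a bound depending only on $t$. The operator $\Pi=\mathcal R\mathcal R^*$ is the orthogonal projection of $L^2$ vector fields onto the closure of $\{D\varphi\,|\,\varphi\in C_c^\infty(\Si)\}$. Hence, for a vector field $F\in L^2\cap L^s$, the field $\Pi F$ is the gradient of a function in $W^{1,2}_{loc}(\Si)$, and
\begin{equation}\label{Riesz}
\dv\Pi F=\dv F,\qquad\|\Pi F\|_{L^s(\Si)}\le C\|F\|_{L^s(\Si)}.
\end{equation}

We call a smooth function $a:[0,\infty)\to(0,\infty)$ \emph{admissible} if $a(t)+2ta'(t)>0$ for all $t$, and $a$ is constant for large $t$. An \emph{$a$-solution} is a weak solution of
\begin{equation}\label{aeq}
\dv X(Du)=0,\qquad X(\zeta)=a(|\zeta|^2)\zeta.
\end{equation}
The function $a\equiv1$ is admissible. For each $L$ there is also an admissible $a_L$ such that
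\begin{equation}\label{aL}
a_L(t)=(1+t)^{-1/2}\qquad\text{for }0\le t\le L^2.
\end{equation}
Indeed, take $a_L(t)=\phi(\sqrt t)/\sqrt t$, where $\phi'>0$, $\phi(y)=y/\sqrt{1+y^2}$ for $y\le L+1$, and $\phi(y)=y$ for large $y$.

The differential of $X$ is $A(\zeta)=aI+2a'\zeta\otimes\zeta$. It is Lipschitz in $\zeta$, and its eigenvalues lie in $[\La^{-1},\La]$ for some $\La=\La(a)$. For any two functions $u,v$,
\begin{equation}\label{Abar}
X(Du)-X(Dv)=\bar A\,D(u-v),\qquad\bar A=\int_0^1A\big(tDu+(1-t)Dv\big)dt,
\end{equation}
and $\bar A$ has the same ellipticity bounds. By classical regularity theory, $a$-solutions are smooth in the interior.

For $\varphi\in W^{1,2}(B_r)$, convex minimization gives a unique $a$-solution $u$ with $u-\varphi\in W_0^{1,2}(B_r)$. We say that $u$ has \emph{boundary data} $\varphi$. By \eqref{Abar}, the solutions $u_1,u_2$ with data $\varphi_1,\varphi_2$ satisfy
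\begin{equation}\label{energy}
S(u_1-u_2,r)\le\La^2S(\varphi_1-\varphi_2,r).
\end{equation}
For an $a$-solution $u$, put
$$\cL_u=\dv\big(A(Du)D\,\cdot\big),\qquad\mu_u=|D^2u|^2+\Ric(Du,Du).$$

\begin{lemma}\label{incr}
There is $C=C(n,a)$ such that every $a$-solution $u$ on $B_{4r}$ satisfies
\begin{equation}\label{Lip}
\sup_{B_{2r}}|Du|\le CS(u,4r).
\end{equation}
If moreover $m_u(4r)<\infty$, then
\begin{equation}\label{increment}
\fint_{B_r}\big(m_u(4r)-|Du|^2\big)+r\Big(\fint_{B_r}\big|D|Du|^2\big|^s\Big)^{1/s}+r^2\fint_{B_r}\mu_u\le C\big(m_u(4r)-m_u(r)\big).
\end{equation}
\end{lemma}

\begin{proof}
For vector fields $Y,Z$ we have
$$\dv(D_ZY)=Z(\dv Y)+\operatorname{tr}(DY\circ DZ)+\Ric(Y,Z).$$
Take $Y=X(Du)$ and $Z=Du$. Then $D_ZY=\frac12A(Du)D|Du|^2$, and therefore
\begin{equation}\label{Boch}
\tfrac12\cL_u|Du|^2=\operatorname{tr}\big(A(Du)\,D^2u\,D^2u\big)+a\Ric(Du,Du)\ge\La^{-1}\mu_u.
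\end{equation}
Now apply (E1) to $|Du|^2$, and (E5) to $m_u(4r)-|Du|^2$.
\end{proof}

If $\tilde a$ is another admissible function, then \eqref{aeq} gives
\begin{equation}\label{resid}
\big|\dv(\tilde a\,Du)\big|=\big|a\lan Du,D(\tilde a/a)\ran\big|\le C(a,\tilde a)\big|D|Du|^2\big|,
\end{equation}
where $a$ and $\tilde a$ are evaluated at $|Du|^2$. In particular, $|\De u|\le C\big|D|Du|^2\big|$.

\section{Gradient estimate for the linearized equation}

In this section $a$ is admissible, and $u$ is an $a$-solution on a neighborhood of $\overline B_R$ with $|Du|\le L$. Constants $C$ depend only on $n,a,L$. We write $\cL=\cL_u$, $m=m_u$ and $z_\psi=\lan Du,D\psi\ran$. Thus
\begin{equation}\label{Lform}
\cL\psi=\dv\big(aD\psi+2a'z_\psi Du\big),
\end{equation}
with $a,a'$ evaluated at $|Du|^2$.

We begin by finding a scale at which $z_\psi$ is nearly constant.

\begin{lemma}\label{flat}
For every $\de\in(0,1)$ there are $\theta,\ep_1>0$, depending only on $n,a,L,\de$, with the following property. Suppose that $r\le R$ and $m(r)-m(r/4)\le\ep_1$. Let $\cL\psi=0$ on $B_r$ with $S(\psi,r)\le1$. Then there are $\bar r\in[\theta r,r/64]$ and $c\in\R$ such that
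$$|c|\le C,\qquad\fint_{B_{\bar r}}|z_\psi-c|^2\le\de^2.$$
The constant $C$ does not depend on $\de$.
\end{lemma}

\begin{proof}
By scaling the metric, $u$ and $\psi$, we may assume $r=4$. For $\tau\in(0,1)$, let $u_\pm$ be the $a$-solutions on $B_1$ with boundary data $u\pm\tau\psi$. Put $e_\pm=u_\pm-(u\pm\tau\psi)$. We have
$$X(Du\pm\tau D\psi)=X(Du)\pm\tau A(Du)D\psi+E_\pm,$$
where
$$|E_\pm|\le C\min\{|\tau D\psi|,|\tau D\psi|^2\}\le C|\tau D\psi|^{1+\gamma}.$$
The fields $X(Du)$, $A(Du)D\psi$ and $X(Du_\pm)$ are divergence free. Testing with $e_\pm\in W_0^{1,2}(B_1)$ and using \eqref{Abar} and (E3), we get
\begin{equation}\label{epm}
S(e_\pm,1)\le C\tau^{1+\gamma}.
\end{equation}
By \eqref{Lip}, $|Du_\pm|\le C$ on $B_{1/2}$. On this ball, $|D(u_\pm-u)|$ is bounded both by $C$ and by $|\tau D\psi|+|De_\pm|$. Hence
\begin{equation}\label{square}
|D(u_\pm-u)|^2\le C\big(|\tau D\psi|^{1+\gamma}+|De_\pm|\big)\qquad\text{on }B_{1/2}.
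\end{equation}

Define
$$Z_\pm=\frac{|Du_\pm|^2-m(4)}{2\tau}.$$
By \eqref{Boch}, $\cL_{u_\pm}Z_\pm\ge0$. Also
$$2\tau(Z_\pm\mp z_\psi)=2\lan Du,De_\pm\ran+|D(u_\pm-u)|^2-\big(m(4)-|Du|^2\big).$$
Since $0\le m(4)-|Du|^2\le L^2$, it follows from \eqref{epm}, \eqref{square}, (E3) and \eqref{increment} that
$$\Big(\fint_{B_{1/2}}|Z_\pm\mp z_\psi|^2\Big)^{1/2}\le C\Big(\tau^\gamma+\frac{\sqrt{\ep_1}}\tau\Big).$$
Given an integer $N\ge1$, choose first $\tau$ and then $\ep_1$ so small that
\begin{equation}\label{Zclose}
\fint_{B_\rho}|Z_\pm\mp z_\psi|^2\le\frac1N\qquad\text{for all }\rho\in[4^{-N-1},1/2].
\end{equation}
By (E1), $Z_\pm\le C_1$ on $B_{1/4}$ for some $C_1=C_1(n,a,L)>0$.

Put $M_j=\sup_{B_{4^{-j}}}Z_+$. By \eqref{Zclose}, the average of $Z_++Z_-$ over $B_{4^{-N-1}}$ is at least $-2$. Therefore
$$C_1\ge M_1\ge\dots\ge M_{N+1}\ge-C_1-2,$$
and $M_j-M_{j+1}\le C/N$ for some $j\in\{1,\dots,N\}$. Let $\bar r=4^{-j-1}$, $c=M_j$ and $f=c-Z_+$. The function $f$ is a nonnegative supersolution on $B_{4\bar r}$, so (E2) gives $\fint_{B_{\bar r}}f\le C/N$. Moreover $f\le2C_1+|Z_++Z_-|$, which implies
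$$f^2\le4C_1f+4|Z_++Z_-|^2.$$
Using \eqref{Zclose} again, we obtain $\fint_{B_{\bar r}}|z_\psi-c|^2\le C/N$. It remains to take $N\ge C\de^{-2}$ and $\theta=4^{-N-2}$.
\end{proof}

The next lemma measures how far a harmonic function is from solving the linearized equation. The bound does not depend on the number of scales.

\begin{lemma}\label{sum}
Let $\bar r\le R$, and let $\xi\in W^{1,2}(B_{\bar r})$ be harmonic. Put $r_k=4^{-k}\bar r/2$. Let $\ell\ge2$ and $\ep=m(\bar r)-m(r_\ell)$. Then, for every $c\in\R$,
$$\sum_{k=2}^\ell r_k\fint_{B_{r_k}}|\cL\xi|\le C\fint_{B_{\bar r}}|z_\xi-c|+C\sqrt\ep\,S(\xi,\bar r).$$
\end{lemma}

\begin{proof}
Write $S=S(\xi,\bar r)$, $z=z_\xi$ and $B^k=B_{r_k}$. By \eqref{Lip}, $|D\xi|\le CS$ on $B^0$. For $1\le k\le\ell$ put
$$\ep_k=m(r_{k-1})-m(r_k),\qquad\ep_k'=m_\xi(r_{k-1})-m_\xi(r_k),\qquad\beta_k=\sqrt{\ep_k\ep_k'}+S\ep_k.$$
Since $\sum\ep_k\le\ep\le L^2$ and $\sum\ep_k'\le CS^2$, we have
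\begin{equation}\label{beta}
\sum_{k=1}^\ell\beta_k\le C\sqrt\ep\,S.
\end{equation}
From \eqref{Lform}, $\De\xi=0$ and $\dv(aDu)=0$, we get
$$\cL\xi=\lan Da,D\xi\ran+a\lan Du,D(2a'z/a)\ran.$$
Thus $|\cL\xi|\le CS\big|D|Du|^2\big|+C|Dz|$ on $B^0$. By \eqref{increment},
\begin{equation}\label{Lxi}
r_k\fint_{B^k}|\cL\xi|\le C\beta_k+Cr_k\fint_{B^k}|Dz|.
\end{equation}

We now estimate $Dz$. The polarized Bochner formula gives $\De z=g+\dv F$, where
$$g=2\lan D^2u,D^2\xi\ran+2\Ric(Du,D\xi),\qquad F=(\De u)D\xi.$$
Since $\Ric\ge0$, we have $|g|\le2\sqrt{\mu_u\mu_\xi}$. Apply \eqref{increment} to $u$ and to $\xi$, and use \eqref{resid}. This yields
$$r_k^2\fint_{B^k}|g|+r_k\Big(\fint_{B^k}|F|^s\Big)^{1/s}\le C\beta_k\qquad(1\le k\le\ell).$$
Let $y_k'\in W^{1,2}_0(B^k)$ solve $\De y_k'=g$. Choose $y_k''$ with $Dy_k''=\Pi(F\chi_{B^k})$, and put $y_k=y_k'+y_k''$. By (E4) and \eqref{Riesz},
\begin{equation}\label{yk}
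r_k\fint_{B^k}|Dy_k|\le C\beta_k,
\end{equation}
and $z-y_k$ is harmonic on $B^k$. For $2\le k\le\ell$ we have
$$z=(z-y_1)+\sum_{j=2}^k(y_{j-1}-y_j)+y_k\qquad\text{on }B^k.$$
By (E1), the Cheng-Yau estimate, \eqref{Poin} and \eqref{yk},
$$r_1\sup_{B^2}|D(z-y_1)|\le Cr_1O(z-y_1,r_1)\le C\fint_{B_{\bar r}}|z-c|+C\beta_1.$$
The function $y_{j-1}-y_j$ is harmonic on $B^j$, so the norm of its gradient is subharmonic there. Hence (E1) and \eqref{yk} give
$$r_j\fint_{B^k}|D(y_{j-1}-y_j)|\le C(\beta_{j-1}+\beta_j)\qquad(2\le j\le k).$$
Altogether,
$$r_k\fint_{B^k}|Dz|\le C4^{-k}\fint_{B_{\bar r}}|z-c|+C\sum_{j=1}^k4^{j-k}\beta_j.$$
Summing over $k$ and using \eqref{beta} and \eqref{Lxi} finishes the proof.
\end{proof}

\begin{proposition}\label{pinch}
There are $\ep_0>0$ and $\Theta_0\ge1$, depending only on $n,a,L$, with the following property. Suppose $0<R_1<R_2\le R$ and $m(R_2)-m(R_1)\le\ep_0$. Then
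\begin{equation}\label{Theta}
S(\psi,\rho)\le\Theta_0S(\psi,r)
\end{equation}
whenever $R_1\le\rho\le r\le R_2$ and $\psi\in W^{1,2}(B_r)$ solves $\cL\psi=0$.
\end{proposition}

\begin{proof}
Let $\Theta$ be the least constant that can replace $\Theta_0$ in \eqref{Theta} for all such $\rho,r,\psi$. By volume comparison, $1\le\Theta\le(R_2/R_1)^{n/2}$. If $\cL\eta=0$ on $B_r$ and $R_1\le\rho\le r\le R_2$, then
\begin{equation}\label{OTheta}
O(\eta,\rho)\le C\Theta\,O(\eta,r).
\end{equation}
This follows from \eqref{Poin} and (E3) when $\rho\le r/4$, and from volume comparison otherwise.

Let $\de\in(0,1)$ be a number to be fixed at the end, and take $\theta,\ep_1$ from Lemma \ref{flat}. We require $\ep_0\le\min\{\ep_1,1\}$. Below, $C_\de$ may depend on $\de$, while $C$ does not.

Let $\rho,r,\psi$ be as in the statement, with $S(\psi,r)\le1$. We claim that, if $\ep_0$ is small in terms of $n,a,L,\de$, then
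\begin{equation}\label{claim}
S(\psi,\rho)\le C_\de+C\de\Theta.
\end{equation}
This is clear when $\rho\ge\theta r/128$, so assume $\rho<\theta r/128$. Then $r/4\ge R_1$, and Lemma \ref{flat} provides $\bar r$ and $c$. Let $\xi$ be the harmonic function on $B_{\bar r}$ with boundary data $\psi$. It satisfies $S(\xi,\bar r)\le S(\psi,\bar r)\le C_\de$.

We first show that $\xi$ is close to $\psi$. Put $f=m(r)-|Du|^2$, $a_0=a(m(r))$ and $a_0'=a'(m(r))$. From \eqref{Lform} and $\dv(aDu)=0$ we get $a_0\De\psi=\dv Y$, where
$$Y=(a_0-a)D\psi-2a'(z_\psi-c)Du-2c\Big(a'-\frac{a_0'}{a_0}a\Big)Du.$$
Thus $|Y|\le C|z_\psi-c|+Cf(1+|D\psi|)$. We have $0\le f\le L^2$ on $B_r$, and $\fint_{B_{r/4}}f\le C\ep_0$ by \eqref{increment}. H\"older's inequality and (E3) give
$$\fint_{B_{r/4}}f^2(1+|D\psi|)^2\le C\ep_0^{\gamma/(1+\gamma)}.$$
Testing with $\psi-\xi$, we obtain for small $\ep_0$
\begin{equation}\label{close}
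S(\psi-\xi,\bar r)\le C\de+C_\de\,\ep_0^{\gamma/(2+2\gamma)}\le C\de.
\end{equation}
In particular, $\fint_{B_{\bar r}}|z_\xi-c|\le C\de$.

Put $r_k=4^{-k}\bar r/2$. Since $\rho<r_3$, there is $\ell\ge2$ with $r_{\ell+2}\le\rho<r_{\ell+1}$. Let $\lambda_k=r_k\fint_{B_{r_k}}|\cL\xi|$. As $r_\ell\ge R_1$, Lemma \ref{sum} gives for small $\ep_0$
\begin{equation}\label{lambda}
\sum_{k=2}^\ell\lambda_k\le C\de+C_\de\sqrt{\ep_0}\le C\de.
\end{equation}
For $2\le k\le\ell$, let $\xi_k$ solve $\cL\xi_k=0$ on $B_{r_k}$ with boundary data $\xi$. By (E4) and \eqref{Poin}, $O(\xi_k-\xi,r_k)\le C\lambda_k$. Together with \eqref{close} and \eqref{lambda}, this yields
$$O(\psi-\xi_2,r_2)\le C\de,\qquad O(\xi_{k-1}-\xi_k,r_k)\le C(\lambda_{k-1}+\lambda_k)\quad(3\le k\le\ell).$$
On $B_{r_\ell}$ we write
$$\psi=\xi+(\xi_\ell-\xi)+\sum_{k=3}^\ell(\xi_{k-1}-\xi_k)+(\psi-\xi_2).$$
By \eqref{Lip}, $O(\xi,r_\ell)\le C_\de$. The functions $\xi_{k-1}-\xi_k$ and $\psi-\xi_2$ are annihilated by $\cL$ on $B_{r_k}$ and $B_{r_2}$ respectively, so \eqref{OTheta} applies to them. With \eqref{lambda} we conclude that
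$$O(\psi,r_\ell)\le C_\de+C\de\Theta.$$
Finally, $S(\psi,\rho)\le CS(\psi,r_{\ell+1})\le C\,O(\psi,r_\ell)$ by (E3). This proves \eqref{claim}.

Taking the supremum in \eqref{claim} gives $\Theta\le C_\de+C\de\Theta$. We fix $\de$ with $C\de\le1/2$, and then fix $\ep_0$. Since $\Theta$ is finite, $\Theta\le2C_\de$.
\end{proof}

The smallness assumption can now be removed, because $m$ is monotone and bounded.

\begin{theorem}\label{linear}
If $\psi\in W^{1,2}(B_R)$ and $\cL_u\psi=0$, then $|D\psi|(p)\le C(n,a,L)\,S(\psi,R)$.
\end{theorem}

\begin{proof}
The function $m$ is continuous and non-decreasing on $(0,R]$, with values in $[0,L^2]$. For any $\rho\in(0,R)$, we can therefore divide $[\rho,R]$ into at most $N=\lfloor L^2/\ep_0\rfloor+1$ intervals, on each of which $m$ increases by at most $\ep_0$. Proposition \ref{pinch} gives $S(\psi,\rho)\le\Theta_0^NS(\psi,R)$. Since $\psi$ is smooth, we may let $\rho\to0$.
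\end{proof}

\section{Differences of solutions and the correspondence between equations}

\begin{theorem}\label{diffa}
Let $a$ be admissible, and let $u,v\in W^{1,2}(B_R)$ be $a$-solutions with $S(u,R)\le L$ and $S(v,R)\le L$. Then
$$\sup_{B_{R/2}}|D(u-v)|\le C(n,a,L)\,O(u-v,R).$$
\end{theorem}

\begin{proof}
We first prove
\begin{equation}\label{center}
|D(u-v)|(p)\le CS(u-v,R).
\end{equation}
For $t\in[0,1]$, let $u_t$ be the $a$-solution on $B_R$ with boundary data $(1-t)u+tv$. Then $u_0=u$ and $u_1=v$. By \eqref{energy} and \eqref{Lip}, $|Du_t|\le C$ on $B_{R/2}$. Fix $t$, and for $t'\ne t$ put $w_{t'}=(u_{t'}-u_t)/(t'-t)$. By \eqref{energy},
$$S(w_{t'},R)\le\La^2S(u-v,R).$$

Interior regularity bounds all derivatives of $Du_{t'}$ on compact subsets of $B_{R/2}$, uniformly in $t'$. These bounds depend on the local geometry, but we use them only for compactness. They show that $Du_{t'}\to Du_t$ in $C^\infty_{loc}(B_{R/2})$ as $t'\to t$. By \eqref{Abar}, $w_{t'}$ solves a linear equation whose coefficients converge smoothly to $A(Du_t)$.

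Hence every sequence $t'\to t$ has a subsequence along which $w_{t'}-w_{t'}(p)$ converges in $C^1_{loc}(B_{R/2})$ to a solution of $\cL_{u_t}\psi=0$. Theorem \ref{linear}, applied on $B_{R/4}$, gives
$$\limsup_{t'\to t}\frac{|Du_{t'}(p)-Du_t(p)|}{|t'-t|}\le CS(u-v,R).$$
This holds for every $t\in[0,1]$, and \eqref{center} follows.

Now let $x\in B_{R/2}$, and apply \eqref{center} on $B_{R/8}(x)$. By \eqref{Abar}, we may then apply (E3) to $u-v$ on $B_{R/2}(x)$. This gives $|D(u-v)|(x)\le C\,O(u-v,R)$.
\end{proof}

Theorem \ref{diff} is the case $a=a_L$ of Theorem \ref{diffa}. We next use the estimate to pass from one equation to another.

\begin{theorem}\label{transfer}
Let $a,\tilde a$ be admissible, and let $u$ be an $a$-solution on $\Si$ with $L=\sup_\Si|Du|<\infty$. There is a Lipschitz $\tilde a$-solution $v$ on $\Si$ with $v-u=o(d_p)$, and it is unique up to a constant. It satisfies $\sup_\Si|Dv|=L$ and
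\begin{equation}\label{rate}
\fint_{B_r}|D(v-u)|\le C(n,a,\tilde a,L)\big(L^2-m_u(r)\big)\qquad\text{for all }r>0.
\end{equation}
\end{theorem}

\begin{proof}
Uniqueness follows from Theorem \ref{diffa} by letting $R\to\infty$.

For $k\in\mathbb Z$, put $r_k=4^k$ and $\ep_k=m_u(r_{k+1})-m_u(r_k)$. Let $v_k$ be the $\tilde a$-solution on $B_{r_k}$ with boundary data $u$. By \eqref{energy} and \eqref{Lip}, $S(v_k,r_k)\le C$, and $|Dv_k|\le C$ on $B_{r_k/2}$.

By \eqref{Abar} for $\tilde a$, the function $v_k-u\in W_0^{1,2}(B_{r_k})$ solves a uniformly elliptic linear equation with right-hand side $-\dv(\tilde a\,Du)$. Therefore (E4), \eqref{resid} and \eqref{increment} give
\begin{equation}\label{vk}
\fint_{B_{r_k}}|D(v_k-u)|\le Cr_k\fint_{B_{r_k}}\big|D|Du|^2\big|\le C\ep_k.
\end{equation}
Apply Theorem \ref{diffa} to $v_{k+1}$ and $v_k$ on $B_{r_k}$. With \eqref{Poin} and \eqref{vk}, we obtain
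\begin{equation}\label{Cauchy}
\sup_{B_{r_k/2}}|D(v_{k+1}-v_k)|\le C(\ep_k+\ep_{k+1}).
\end{equation}
Since $\sum_{j\ge k}\ep_j=L^2-m_u(r_k)$, the functions $v_k-v_k(p)$ converge in $C^1_{loc}(\Si)$ as $k\to\infty$. Their limit $v$ is a Lipschitz $\tilde a$-solution. From \eqref{vk} and \eqref{Cauchy},
$$\fint_{B_{r_k/2}}|D(v-u)|\le C\big(L^2-m_u(r_k)\big).$$
Choosing $k$ with $r\le r_k/2<4r$ gives \eqref{rate}.

Let $w=v-u$, and let $L'>0$ be a Lipschitz constant for $w$. By \eqref{Poin} and \eqref{rate}, there are constants $c_r$ with $\fint_{B_r}|w-c_r|=o(r)$. Suppose $|w(x)-c_r|\ge\lambda r$ for some $x\in B_{r/2}$ and $\lambda\in(0,L']$. Then $|w-c_r|\ge\lambda r/2$ on $B_{\lambda r/(2L')}(x)\subset B_r$, and so
$$\fint_{B_r}|w-c_r|\ge C^{-1}\lambda r(\lambda/L')^n.$$
For fixed $\lambda$ this is impossible when $r$ is large. Thus $\sup_{B_{r/2}}|w-c_r|=o(r)$, which implies $w=o(d_p)$.

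Finally, \eqref{increment} shows that $\fint_{B_r}|Du|^2\to\sup_\Si|Du|^2$ as $r\to\infty$, and the same holds for $v$. The two limits agree by \eqref{rate}.
\end{proof}

\section{Minimal graphs of linear growth}

Let $u$ be an entire solution of \eqref{MSE}, let $M\subset\Si\times\R$ be its graph, and put $W=\sqrt{1+|Du|^2}$. We write $\na,\De_M$ for the gradient and Laplacian of $M$, and $\bn,\overline\De$ for those of $\Si\times\R$. Extend the upward unit normal $\n$ of $M$ to $\Si\times\R$ by vertical translation. By \eqref{MSE}, $\n$ is divergence free. Until the end of the proof of Proposition \ref{grad}, constants depend only on $n$, and $\|\cdot\|_t$ is the norm of $L^t(M)$.

Test \eqref{MSE} with $\eta\min\{\max\{u-t,0\},r\}$, where $\eta$ is a cut-off function for $B_r(x)\subset B_{2r}(x)$. Since $W\le1+|Du|^2/W$, we get the usual area bound
\begin{equation}\label{area}
\mathcal H^n\big(M\cap(B_r(x)\times[t,t+r])\big)\le CV(x,r)
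\end{equation}
for all $x\in\Si$, $t\in\R$ and $r>0$.

\begin{lemma}\label{Nash}
If $f\in C_c^\infty(M\cap(B_R\times\R))$ and $0<\rho\le R$, then
$$\|f\|_2^2\le C\rho^2\|\na f\|_2^2+C\Big(\frac R\rho\Big)^n\frac{\|f\|_1^2}{V(p,R)}.$$
\end{lemma}

\begin{proof}
Let $b\in W^{1,2}(\Si\times\R)$ be the weak solution of $(\rho^{-2}-\overline\De)b=f\,\mathcal H^n|_M$, and put
$$E=\int_Mbf=\int_{\Si\times\R}\big(|\bn b|^2+\rho^{-2}b^2\big).$$
The single layer potential $b$ is continuous, and smooth up to $M$ from either side. Denote its restrictions above and below $M$ by $b^+$ and $b^-$. Their derivatives in the direction $\n$ satisfy $b^-_\n-b^+_\n=f$. Put
$$J^2=\int_{(\Si\times\R)\setminus M}|\bn^2b|^2,\qquad T^2=\int_M\big(|\bn b^+|^2+|\bn b^-|^2\big).$$

Away from $M$, the field $Y=\bn^2b(\bn b)-(\overline\De b)\bn b$ satisfies $\overline{\dv}\,Y\ge|\bn^2b|^2-\rho^{-4}b^2$ by Bochner's formula. Since $M$ is minimal, on either side of $M$ we have
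$$\lan Y,\n\ran=\lan\na b_\n,\na b\ran-b_\n\De_Mb-\lan\bn_{\na b}\n,\na b\ran.$$
The last term is the same on both sides. Apply the divergence theorem to $\chi^2Y$ on each side and add, where $\chi$ is a cut-off function equal to $1$ near the support of $f$. The boundary terms add up to
$$\int_M\big(\lan\na f,\na b\ran-f\De_Mb\big)=2\int_M\lan\na f,\na b\ran.$$
The term containing $\bn\chi$ is at most $C\sup|\bn\chi|\big(\int\chi^2|\bn^2b|^2+E\big)$. Letting $\chi\to1$ with $\sup|\bn\chi|\to0$, we find that $J$ is finite and
$$J^2\le\rho^{-2}E+2\int_M\lan\na f,\na b\ran.$$
In the same way, the divergence theorem for $\chi|\bn b|^2\n$ on each side gives $T^2\le2\sqrt E\,J$. Hence
$$T^4\le4\rho^{-2}E^2+8E\|\na f\|_2T.$$
By Young's inequality and the jump relation,
\begin{equation}\label{fE}
\|f\|_2^2\le2T^2\le C\rho^2\|\na f\|_2^2+CE/\rho.
\end{equation}

Let $H_t$ be the heat kernel of $\Si\times\R$. Then
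$$E=\int_0^\infty e^{-t/\rho^2}\int_M\int_MH_t(P,Q)f(P)f(Q)\,dt.$$
By Li-Yau \cite{LY}, if $P$ lies over $x\in\Si$, then
$$H_t(P,Q)\le\frac C{\sqrt t\,V(x,\sqrt t)}\,e^{-d(P,Q)^2/(5t)}.$$
With \eqref{area}, a sum over dyadic balls gives $\int_MH_t(P,\cdot)\le Ct^{-1/2}$.

Let $\kappa\in(0,1)$. For $t\le\kappa^2\rho^2$ we use this last bound and Schur's test. For $t\ge\kappa^2\rho^2$ we use the pointwise bound and $V(x,\sqrt t)\ge(\kappa\rho/2R)^nV(p,R)$, valid for $x\in B_R$. This yields
$$E/\rho\le C\kappa\|f\|_2^2+C\Big(\frac R{\kappa\rho}\Big)^n\frac{\|f\|_1^2}{V(p,R)}.$$
Insert this in \eqref{fE}, and choose $\kappa=\kappa(n)$ small.
\end{proof}

\begin{proposition}\label{grad}
For every $p\in\Si$ and $R>0$,
$$\log W(p)\le C\Big(1+\frac{u(p)-\inf_{B_{3R}(p)}u}R\Big).$$
In particular, every $u\in\mathscr M_1(\Si)$ has bounded gradient.
\end{proposition}

\begin{proof}
Assume $u(p)=0$. Put $K=-R^{-1}\inf_{B_{3R}}u$, $V=V(p,R)$ and $\omega=\log W$. The Jacobi equation for $1/W$ and $\Ric\ge0$ give
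\begin{equation}\label{omega}
\De_M\omega\ge|\na\omega|^2.
\end{equation}

Let $\nu=n+1>2$ and $\mathcal Q(f)=R^2\|\na f\|_2^2+\|f\|_2^2$. For $f$ as in Lemma \ref{Nash},
$$\|f\|_2^2\le Ct^2\mathcal Q(f)+Ct^{-\nu}V^{-1}\|f\|_1^2\qquad\text{for all }t>0.$$
Indeed, this follows from the lemma when $t\le1$, and is trivial when $t\ge1$. Optimizing in $t$ gives a Nash inequality of dimension $\nu$. By the equivalence of Nash and Sobolev inequalities \cite{BCLS}, it implies
$$\|f\|^2_{2\nu/(\nu-2)}\le CV^{-2/\nu}\mathcal Q(f).$$
Moser iteration on $M$, with cut-off functions of the ambient distance, then yields
\begin{equation}\label{mean}
\omega(p)\le\frac CV\int_{M\cap(B_R\times(-R,R))}\omega.
\end{equation}

Let $M'=M\cap(B_{2R}\times(-\infty,R])$. By \eqref{area}, the area of $M\cap(B_{3R}\times(-\infty,2R])$ is at most $C(1+K)V$. By \eqref{omega}, $\int_M\varphi^2|\na\omega|^2\le4\int_M|\na\varphi|^2$ for compactly supported $\varphi$. A cut-off function and the Cauchy-Schwarz inequality therefore give
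\begin{equation}\label{Mprime}
\int_{M'}\big(R|\na\omega|+1\big)\le C(1+K)V.
\end{equation}
Let $\eta$ be a cut-off function for $B_R\subset B_{2R}$ with $|D\eta|\le1/R$. Test \eqref{MSE} with $\omega\eta\min\{2R,\max\{R-u,0\}\}$. Since $|D\omega|\le W|\na\omega|$ and $\omega\le W$, we get
$$\int_{B_R\cap\{|u|<R\}}\omega\frac{|Du|^2}W\le2\int_{B_{2R}\cap\{u<R\}}\big(R|D\omega|+\omega\big)\le2\int_{M'}\big(R|\na\omega|+1\big).$$
As $\omega W\le\omega|Du|^2/W+1$, this inequality together with \eqref{mean} and \eqref{Mprime} shows $\omega(p)\le C(1+K)$.

If $u\in\mathscr M_1(\Si)$, letting $R\to\infty$ gives a bound for $W(p)$ that does not depend on $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $h\in\mathscr H_1(\Si)$. By \cite{CY}, $L=\sup_\Si|Dh|$ is finite. Theorem \ref{transfer}, with $a\equiv1$ and $\tilde a=a_L$, gives an $a_L$-solution $u$ such that $u(p)=h(p)$, $u-h=o(d_p)$ and $\sup_\Si|Du|=L$. By \eqref{aL}, $u$ solves \eqref{MSE}.

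Any other entire solution $v$ of \eqref{MSE} with $v-h=o(d_p)$ belongs to $\mathscr M_1(\Si)$. It has bounded gradient by Proposition \ref{grad}. Letting $R\to\infty$ in Theorem \ref{diff} shows that $v-u$ is constant. Thus $\Phi$ is well defined. It is injective, since a harmonic function of sublinear growth is constant.

Conversely, let $u\in\mathscr M_1(\Si)$. By Proposition \ref{grad}, $u$ is a Lipschitz $a_L$-solution for some $L$. Theorem \ref{transfer}, with $a=a_L$ and $\tilde a\equiv1$, gives $h\in\mathscr H_1(\Si)$ with $\Phi(h)=u$.

It remains to prove \eqref{bilip}. Since $(u_1-u_2)-(h_1-h_2)=o(d_p)$, Theorem \ref{diffa} gives
$$\sup_\Si|D(u_1-u_2)|\le C\limsup_{R\to\infty}O(h_1-h_2,R)\le C\sup_\Si|D(h_1-h_2)|.$$
The opposite inequality follows by exchanging the two equations.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dim}]
The map $\Phi$ preserves the value at $p$ and the Lipschitz constant, so \eqref{bilip} shows that it is a homeomorphism. Hence (1) follows from \cite{LT} and \cite{CCM}.

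For (2), take $w=\Phi(\alpha\Phi^{-1}u+\beta\Phi^{-1}v)$.

For (3), recall that the graph of $u$ is totally geodesic exactly when $D^2u=0$. A function with vanishing Hessian belongs to both $\mathscr H_1(\Si)$ and $\mathscr M_1(\Si)$, and it is fixed by $\Phi$. Since $\Phi$ is a bijection, (3) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{half}]
The assumption implies $v\in\mathscr M_1(\Si)$. The negative part of the harmonic function $\Phi^{-1}v-\Phi^{-1}u$ is $o(d_p)$, so this function is constant by \cite{CY}. As $\Phi(h+c)=\Phi(h)+c$ for every constant $c$, the function $v-u$ is constant too.
\end{proof}

\section{Appendix: two linear estimates}

\begin{proof}[Proof of \textup{(E4)}]
We may assume $r=1$ and $\fint_{B_1}|g|=1$. Write $|U|=\mathcal H^n(U)/V(p,1)$ for $U\subset B_1$, and put $\kappa=n/(n-1)$. Let $\eta_k$ be the truncation of $\eta$ at the levels $\pm k$. Testing with $\eta_k$ gives $\fint_{B_1}|D\eta_k|^2\le\La k$. The Sobolev inequality with exponent $2\kappa$ then yields $|\{|\eta|>k\}|\le Ck^{-\kappa}$. Hence
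$$|\{|D\eta|>t\}|\le Ck^{-\kappa}+\La kt^{-2}.$$
For $k=t^{2/(\kappa+1)}$, the right-hand side is $Ct^{-2\kappa/(\kappa+1)}$. Since $2\kappa/(\kappa+1)>1$, integration in $t$ gives $\fint_{B_1}|D\eta|\le C$.
\end{proof}

\begin{proof}[Proof of \textup{(E5)}]
By adding a small constant to $f$ and scaling, we may assume $r=1$ and $\inf_{B_1}f=1$. Then $\fint_{B_2}f^q\le C$ by (E2). Put $\beta=(q-1)/2$, and define $s\in(1,2)$ by $(1+\beta)s/(2-s)=q$.

Test $\cL f\le0$ with $\varphi^2f^{-\beta}$, where $\varphi$ is a cut-off function for $B_{3/2}\subset B_2$. This gives
$$\fint_{B_{3/2}}f^{-1-\beta}|Df|^2\le C\fint_{B_2}f^{1-\beta}\le C.$$
By H\"older's inequality,
$$\fint_{B_{3/2}}|Df|^s\le\Big(\fint_{B_{3/2}}f^{-1-\beta}|Df|^2\Big)^{s/2}\Big(\fint_{B_{3/2}}f^q\Big)^{1-s/2}\le C.$$
Finally, testing $\cL f\le-\mu$ with a cut-off function for $B_1\subset B_{3/2}$ gives $\fint_{B_1}\mu\le C\fint_{B_{3/2}}|Df|\le C$.
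\end{proof}

\end{document}
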